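\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dD}{\mathrm d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tphi}{\widetilde\phi}
\newcommand{\tmu}{\widetilde\mu}
\newcommand{\tU}{\widetilde U}
\newcommand{\tL}{\widetilde L}
\newcommand{\hk}{\widehat\kappa}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\title[Uniform spectral gap for the inertial Coulomb gas]
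{A spectral gap independent of the number of particles for the inertial
Coulomb gas in every dimension $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the kinetic Langevin dynamics of $N$ confined particles in $\R^d$,
$d\geq3$, with a repulsive Coulomb interaction in the mean-field scaling. Lu and
Mattingly proved that it is geometrically ergodic and asked how the rate depends
on $N$. We show that it converges exponentially in $L^2$ of the Gibbs measure,
with a rate and a prefactor which do not depend on $N$ and with no remainder term.
The result holds at every temperature, for non-convex confinements and for all
observables, and the rate has the optimal order in the friction. In dimension
$d\geq4$, where close encounters are no longer rare, it follows from an elliptic
$H^2$ estimate whose constant is independent of $N$, although the Hessian of the
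potential is not bounded from below. In dimension three we combine two correctors
acting at different scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The Langevin dynamics of point charges is a basic model of a plasma in contact
with a heat bath, and it is also used to sample Coulomb gases. Its relaxation is
hard to quantify for two reasons. The noise acts only on the velocities, and the
force is singular when two particles meet.

Let $d\geq3$, $\beta>0$ and $\gamma>0$. The positions and velocities of the
particles solve
\begin{equation}\label{sde}
\dD x_i=v_i\,\dD t,\qquad
\dD v_i=-\nabla_iU(x)\,\dD t-\gamma\,v_i\,\dD t+\sqrt{2\gamma}\,\dD B_i,
\qquad 1\leq i\leq N,
\end{equation}
where the $B_i$ are independent Brownian motions and
\[
U(x)=\sum_{i}V(x_i)+\frac\beta N\sum_{i<j}\frac1{|x_i-x_j|^{d-2}}.
\]
The potential $U$ is defined on the set $\Omega\subset\R^{dN}$ of configurations
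of distinct points. The temperature has been absorbed in $V$ and $\beta$. We
assume that
\begin{equation}\label{hyp}
V\in C^\infty(\R^d),\qquad \nabla^2V\in L^\infty,\qquad
\lim_{|x|\to\infty}|\nabla V(x)|=\infty,\qquad \int e^{-V}\dD x=1.
\end{equation}
Thus $V$ may be quadratic, or have several wells.

Let $\mu\propto e^{-U}\dD x$ be the Gibbs probability measure, $\cM$ the standard
Gaussian measure on $\R^{dN}$, and $\pi=\mu\otimes\cM$. The density $h$ of the law
of \eqref{sde} with respect to $\pi$ satisfies
\begin{equation}\label{kfp}
\partial_th=\cK h:=-v\cdot\nabla_xh+\nabla U\cdot\nabla_vh
+\gamma\,(\Delta_vh-v\cdot\nabla_vh),\qquad h(0)=h_{\rm in}.
\end{equation}
We refer to \cite{CG,LM} for the construction of the process. Equation
\eqref{kfp} is solved in $L^2(\pi)$ by Lemma \ref{lem:core} below.

\subsection{Long time asymptotics}

For a fixed number of particles, convergence to equilibrium with singular forces
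is well understood, through Lyapunov functions \cite{HM,LM} and through
hypocoercivity \cite{CG,BGH,CHSG,CGP}. Some of these rates are explicit, but they
are not uniform in $N$. The Coulomb system \eqref{sde} is treated by Lu and
Mattingly, who leave open the dependence of the rate on $N$ \cite[Section 6]{LM}.
Rates independent of $N$ are known for regular interactions \cite{GLWZ,GM,CLRW}.
They also follow from a uniform Poincar\'e inequality when $\nabla^2U$ is
uniformly bounded from below \cite{CLW}. Here $\nabla^2U$ is not bounded from
below, even for $N=2$.

Recent progress concerns the overdamped dynamics. Becker and Menegaki \cite{BM}
proved a uniform Poincar\'e inequality for $\mu$ when $V$ is quadratic and $\beta$
is small. Guillin, Liu, Nectoux and Wu \cite{GLNW} obtained explicit constants on
the torus, together with a logarithmic Sobolev inequality for $d=3$, again for
small $\beta$. A uniform Poincar\'e inequality for quadratic $V$ and all $\beta$
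is announced in \cite{Ros}. These inequalities give no control on second
derivatives, which is what the passage to \eqref{kfp} usually requires.

Our first result is the following.

\begin{theorem}\label{th:1}
Let $d\geq3$ and $\beta>0$, and assume \eqref{hyp}. There exist $c>0$ and $N_0$,
depending only on $d$, $\beta$ and $V$, with the following property. For all
$N\geq N_0$, $\gamma>0$ and $h_{\rm in}\in L^2(\pi)$, the solution of \eqref{kfp}
satisfies
\[
\|h(t)-h_\infty\|_{L^2(\pi)}\leq
\sqrt3\,\exp\Big(-\frac{c\,\gamma}{(1+\gamma)^2}\,t\Big)\,
\|h_{\rm in}-h_\infty\|_{L^2(\pi)},\qquad t\geq0,
\]
where $h_\infty=\int h_{\rm in}\,\dD\pi$.
\end{theorem}

There is no smallness condition on $\beta$, and $h_{\rm in}$ need not be symmetric
in the particles. By duality, the same bound holds for the transition semigroup.
All equilibrium time correlations, including those of the fluctuation fields
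$N^{-1/2}\sum_ig(x_i,v_i)$, therefore decay at a common rate. The order
$\min(\gamma,\gamma^{-1})$ is optimal, see Remark \ref{rem:opt}.

\subsection{A corrector with bounds independent of $N$}

We use the $L^2$ hypocoercivity method of H\'erau \cite{Her} and of Dolbeault,
Mouhot and Schmeiser \cite{DMS}, written in terms of velocity moments as in
\cite{FK}. It adds to the $L^2$ norm the product of the current with a vector
field built from the density. Our second result provides this vector field.

Unless otherwise indicated, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to
$L^2(\mu)$, and matrices carry the Hilbert--Schmidt norm. We write $L^2_0(\mu)$
for the functions of mean zero, and we set
\[
\nabla^*\xi=-\dv\xi+\nabla U\cdot\xi,\qquad L=\nabla^*\nabla .
\]

\begin{theorem}\label{th:2}
Under the assumptions of Theorem \ref{th:1}, there exist $C$ and $N_0$, depending
only on $d$, $\beta$ and $V$, with the following property. For $N\geq N_0$ there
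is a linear map $\cB:L^2_0(\mu)\to H^1_{\rm loc}(\Omega;\R^{dN})$ such that
\begin{align}
\|\cB f\|+\|\nabla\cB f\|&\leq C\|f\|,&& f\in L^2_0(\mu),\label{B1}\\
\|\cB\nabla^*J\|&\leq C\|J\|,&& J\in C_c^\infty(\Omega;\R^{dN}),\label{B2}\\
\langle\nabla f,\cB f\rangle&\geq\|f\|^2,&&
f\in L^2_0(\mu)\cap(C_c^\infty(\Omega)+\R).\label{B3}
\end{align}
If $d\geq4$, one can take $\cB=\nabla L^{-1}$. In that case
$\|\nabla^2u\|\leq C\|Lu\|$ for every $u$ in the domain of $L$.
\end{theorem}

\begin{remark}
The interaction of two particles becomes of order one at the distance $a$ given by
$a^{d-2}=\beta/N$. The number of pairs within this distance is of order
$N^2a^d\sim N^{(d-4)/(d-2)}$. It tends to zero only for $d=3$, and it diverges for
$d\geq5$. This is why we give two constructions of $\cB$. A related obstruction,
which prevents a comparison of $\mu$ with a product measure when $d\geq4$, is
discussed in \cite{GLNW}.
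\end{remark}

The paper is organized as follows. Section \ref{sec:2} deduces Theorem \ref{th:1}
from Theorem \ref{th:2}. Section \ref{sec:3} contains the estimates on the Gibbs
measure. Theorem \ref{th:2} is proved in Section \ref{sec:4} for $d\geq4$ and in
Section \ref{sec:5} for $d=3$. Section \ref{sec:6} lists some remaining questions.

Throughout, $c$ and $C$ denote positive constants depending only on $d$, $\beta$
and $V$. Any other dependence is shown by a subscript, until the corresponding
parameter has been fixed. We always assume that $N$ is large enough.

\section{Long time behavior}\label{sec:2}

\subsection{Outline of the proof of Theorem \ref{th:1}}
We introduce the moments
\[
f=\int h\,\dD\cM,\qquad J=\int v\,h\,\dD\cM,\qquad
P=\int(v\otimes v-I)\,h\,\dD\cM .
\]
The friction dissipates $h-f$, which controls $J$ and $P$. The equation for $J$
contains $-\nabla f$. By \eqref{B3}, the time derivative of
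$\langle J,\cB f\rangle$ then provides the missing dissipation of $f$.

\subsection{Basic properties}
Since $\nabla^2V$ is bounded, Jensen's inequality gives
$e^{-V(x)}\leq C\int_{B(x,1)}e^{-V}$. Hence $e^{-V}$ is bounded and $V\to\infty$
at infinity. In particular the sublevel sets of $U$ are compact in $\Omega$.
Moreover $|\nabla V|^2\leq C(V-\inf V)$.

\begin{lemma}\label{lem:core}
The closure of $\cK$, defined on $C_c^\infty(\Omega\times\R^{dN})$, generates a
contraction semigroup on $L^2(\pi)$. The constants belong to its kernel.
\end{lemma}

\begin{proof}
The argument is classical, see \cite[Chapter 5]{HN}. The operator $\cK$ is
dissipative. Let $h$ be orthogonal to the range of $1-\cK$. Then $h=\cK^*h$ in the
sense of distributions, so $h$ is smooth by H\"ormander's theorem.

Let $H=U+|v|^2/2$ and $\chi_n=\chi(H/n)$, where $\chi$ is smooth, equal to $1$ on
$(-\infty,1]$ and to $0$ on $[2,\infty)$. The function $\chi_n$ has compact
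support and is annihilated by the transport part of $\cK$. Testing with
$\chi_n^2h$ gives
\[
\|\chi_nh\|^2_{L^2(\pi)}\leq\gamma\|h\nabla_v\chi_n\|^2_{L^2(\pi)}=O(1/n).
\]
Thus $h=0$, and the Lumer--Phillips theorem applies. Finally $\chi_n\to1$ and
$\cK\chi_n\to0$ in $L^2(\pi)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:1}}
We assume Theorem \ref{th:2}, and we may suppose that $h_\infty=0$. Set
$g=\|h-f\|_{L^2(\pi)}$. The Gaussian Poincar\'e inequality and the orthogonality
of Hermite polynomials give
\[
g\leq\|\nabla_vh\|_{L^2(\pi)},\qquad \|J\|\leq g,\qquad\|P\|\leq\sqrt2\,g,
\qquad\|h\|^2_{L^2(\pi)}=g^2+\|f\|^2 .
\]
We define the modified energy
\[
\cE[h]=\frac12\|h\|^2_{L^2(\pi)}+\alpha\,\langle J,\cB f\rangle,
\qquad\alpha=\frac{c_0\,\gamma}{(1+\gamma)^2}.
\]
By \eqref{B1}, for $c_0$ small enough,
$\frac14\|h\|_{L^2(\pi)}^2\leq\cE[h]\leq\frac34\|h\|_{L^2(\pi)}^2$.

Let $h\in C_c^\infty(\Omega\times\R^{dN})+\R$ have mean zero. Then $J$ and $P$ are
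smooth and compactly supported in $\Omega$. The density and the current of $\cK h$
are
\[
\nabla^*J\qquad\text{and}\qquad-\nabla f+\nabla^*P-\gamma J .
\]
The derivative of $\cE$ at $h$ in the direction $\cK h$ is therefore
\[
-\gamma\|\nabla_vh\|^2_{L^2(\pi)}
+\alpha\Big(-\langle\nabla f,\cB f\rangle+\langle P,\nabla\cB f\rangle
-\gamma\langle J,\cB f\rangle+\langle J,\cB\nabla^*J\rangle\Big).
\]
By \eqref{B1}--\eqref{B3} and Young's inequality, this is at most
\[
-\big(\gamma-C\alpha(1+\gamma)^2\big)g^2-\frac\alpha2\|f\|^2
\leq-\frac\alpha2\|h\|^2_{L^2(\pi)}\leq-\frac{2\alpha}3\,\cE[h],
\]
if $c_0$ is small. Since $\cE$ is a bounded quadratic form, Lemma \ref{lem:core}
extends this inequality to every $h$ of mean zero in the domain of $\cK$.
Gronwall's lemma and a density argument conclude the proof. \qed

\begin{remark}\label{rem:opt}
If the estimate of Theorem \ref{th:1} holds with a rate $\varsigma$, then
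$\varsigma^2\Var_\pi h\leq3\|\cK h\|^2_{L^2(\pi)}$ on the domain of $\cK$. We apply
this to two functions, using the cut-offs $\chi_n$. For $h=H$ we have
$\cK h=\gamma(dN-|v|^2)$ and $\Var_\pi h\geq dN/2$, so $\varsigma\leq C\gamma$. For
$h=e\cdot(x_1-v_1/\gamma)$ with $|e|=1$, we have
$\cK h=-e\cdot\nabla_1U/\gamma$. Lemma \ref{lem:one} below gives
$\|\nabla_1U\|\leq C$ and $\Var_\pi h\geq c$, so $\varsigma\leq C/\gamma$.
\end{remark}

\section{Estimates on the Gibbs measure}\label{sec:3}

We set
\[
\lambda=\frac\beta N=a^{d-2},\qquad\phi(x)=\frac{\lambda}{|x|^{d-2}},\qquad
r_{ij}=|x_i-x_j|,\qquad\phi_{ij}=\phi(x_i-x_j).
\]
With $n=x/|x|$, we have
\begin{equation}\label{hess}
\nabla^2\phi=(d-2)\,\frac{\phi}{|x|^2}\,(d\,n\otimes n-I).
\end{equation}

Fix a smooth radial probability density $\eta$, supported in the unit ball, with
$\widehat\eta\geq0$. For $R\geq2$, let $\tphi$ be the convolution of $\phi$ with
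$(Ra)^{-d}\eta(\cdot/Ra)$. It is smooth, superharmonic and positive definite. By
Newton's theorem and scaling,
\begin{equation}\label{smear}
\begin{gathered}
0\leq\tphi\leq\phi,\qquad|\nabla\tphi|\leq|\nabla\phi|,\qquad
\tphi=\phi\ \text{ for }|x|\geq Ra,\\
|\nabla^2\tphi|\leq\frac{C\lambda}{(|x|+Ra)^{d}}\leq\frac{C}{R\,|x|^2}.
\end{gathered}
\end{equation}
We define $\tU$, $\tmu$ and $\tL$ by replacing $\phi$ with $\tphi$. In this
section, $(\varphi,\nu)$ stands for either $(\phi,\mu)$ or $(\tphi,\tmu)$.

\subsection{One particle in the field of the others}
The conditional law of one particle under $\nu$ has a density of the form
\begin{equation}\label{sigma}
\sigma=Z^{-1}e^{-W},\qquad W=V+\Psi,\qquad\Psi=\sum_l\varphi(\cdot-y_l),
\end{equation}
with at most $N$ poles $y_l$. The ground state transform and the tail estimate in
the next lemma are those of \cite{BM}. We give a proof which covers all $\beta$.

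\begin{lemma}\label{lem:one}
Uniformly in the poles, $\sigma\leq Ce^{-V}$. Moreover, every bounded Lipschitz
function $z$ satisfies
\begin{align}
\int|\nabla(z\sqrt\sigma)|^2+\frac14\int|\nabla W|^2z^2\sigma
&\leq\int|\nabla z|^2\sigma+C\int z^2\sigma,\label{gs}\\
\Var_\sigma z&\leq C\int|\nabla z|^2\sigma.\label{p1}
\end{align}
\end{lemma}

\begin{proof}
We have $\Psi\geq0$ and $\int\Psi e^{-V}\leq C$. Jensen's inequality gives
$c\leq Z\leq1$, which proves the first claim.

Put $y=z\sqrt\sigma$. If $z$ has compact support, then
\[
\int|\nabla z|^2\sigma=\int\Big|\nabla y+\frac y2\nabla W\Big|^2
=\int|\nabla y|^2+\Big(\frac14|\nabla W|^2-\frac12\Delta W\Big)y^2 .
\]
Singular poles do not contribute, because $\sigma$ vanishes there to infinite
order. Since $\Delta W\leq C$, this proves \eqref{gs}. The general case follows by
truncation.

Let $X$ denote the right-hand side of \eqref{gs}. We can write
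$|\nabla\Psi|\leq C+Q$ with $\|Q\|_{L^1}\leq C$. Given $T$, for $\varrho$ large we
have $|\nabla W|\geq T$ on $\{|x|>\varrho,\ Q\leq T\}$, while
$|\{Q>T\}|\leq C/T$. By \eqref{gs} and Sobolev's inequality,
\begin{equation}\label{tail}
\int_{|x|>\varrho}y^2\leq\eps(\varrho)X,
\end{equation}
where $\eps(\varrho)\to0$ as $\varrho\to\infty$, uniformly in the poles.

Call a pair $(x,x')$ good if $x,x'\in B_\varrho$ and $\Psi\leq T$ on the segment
$[x,x']$. Write $x_t=(1-t)x+tx'$. For $G\geq0$,
\begin{equation}\label{seg}
\iint_{B_\varrho^2}\int_0^1G(x_t)\,\dD t\,\dD x\,\dD x'
\leq2^d|B_\varrho|\int_{B_\varrho}G .
\end{equation}
Almost everywhere,
$\sup_{[x,x']}\Psi\leq\Psi(x)+2\varrho\int_0^1|\nabla\Psi(x_t)|\,\dD t$. By
\eqref{seg}, the bad pairs in $B_\varrho^2$ have measure at most $C_\varrho/T$.
Thus $p(x)=\sigma\{x':(x,x')\text{ is bad}\}$ satisfies
\[
p\leq\one_{|x|>\varrho}+\sigma(B_\varrho^c)+p_T,\qquad 0\leq p_T\leq1,\qquad
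\|p_T\|_{L^1}\leq C_\varrho/T .
\]

Now let $\int z\sigma=0$, so that
$\int z^2\sigma=\frac12\iint|z(x)-z(x')|^2\sigma(x)\sigma(x')$. On good segments
$\sigma\geq c_{\varrho,T}$. By \eqref{seg}, the good pairs contribute at most
$C_{\varrho,T}\int|\nabla z|^2\sigma$. The bad pairs contribute at most
$2\int py^2$. By \eqref{tail} and Sobolev's inequality, this is an arbitrarily
small multiple of $X$ if we choose first $\varrho$ and then $T$ large. This proves
\eqref{p1}.
\end{proof}

Set $z'=z-\int z\sigma$. Lemma \ref{lem:one}, with the inequalities of Hardy and
Sobolev, gives for all $x_0\in\R^d$ and $E\subset\R^d$
\begin{align}
\int\big(|x-x_0|^{-2}+|\nabla W|^2\big)z'^2\sigma&\leq C\int|\nabla z|^2\sigma,
\label{cent}\\
\int_Ez'^2\sigma&\leq C|E|^{2/d}\int|\nabla z|^2\sigma.\label{sob}
\end{align}
We apply \eqref{cent} in the variable $x_j$, with $x_0=x_i$, and use that $\sigma$
is bounded to treat the conditional mean. Summing over $j$, we get for every $i$
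and $\varrho>0$
\begin{equation}\label{tag}
\sum_{j\neq i}\int_{r_{ij}\leq\varrho}\frac{z^2}{r_{ij}^2}\,\dD\nu
\leq C\int|\nabla z|^2\dD\nu+CN\varrho^{d-2}\int z^2\dD\nu .
\end{equation}
Summing \eqref{gs} over the particles gives
\begin{equation}\label{force}
\int|\nabla U|^2z^2\dD\mu\leq4\|\nabla z\|^2+CN\|z\|^2,
\end{equation}
and the same inequality holds for $\tU$ and $\tmu$.

\begin{lemma}\label{lem:esa}
The operator $L$ is essentially self-adjoint on $C_c^\infty(\Omega)$, and $\tL$ is
essentially self-adjoint on $C_c^\infty(\R^{dN})$.
\end{lemma}

\begin{proof}
Let $h\in L^2(\mu)$ solve $h+Lh=0$ in $\Omega$, and set
$\chi=(e^{-\eps U}-1/n)_+$. Testing with $\chi^2h$ gives
\[
\|\chi h\|^2+\|\nabla(\chi h)\|^2\leq\eps^2A,\qquad
A=\int|\nabla U|^2e^{-2\eps U}h^2\dD\mu .
\]
Here $A<\infty$, because $|\nabla U|e^{-\eps U}$ is bounded. We apply \eqref{force}
to $\chi h$ and let $n\to\infty$, which yields $A\leq CN\eps^2A$. For small $\eps$
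we get $A=0$, and then $h=0$. The proof for $\tL$ is the same.
\end{proof}

By \eqref{force} and the cut-offs $\chi(U/n)$, the constants belong to the form
domains. We shall also use Bochner's identity. For a vector field $\xi\in H^1$
with compact support in $\Omega$, it reads
\begin{equation}\label{boch}
\|\nabla\xi\|^2=\|\nabla^*\xi\|^2+\frac12\|\nabla\xi-\nabla\xi^{\top}\|^2
-\int\xi\cdot\nabla^2U\,\xi\,\dD\mu .
\end{equation}
The analogous identity holds for $\tmu$.

\subsection{The Poincar\'e inequality}
Given all the particles but two, the remaining pair has the density
\begin{equation}\label{pair}
\nu_2(x,x')=Z_2^{-1}\sigma(x)\,\sigma(x')\,e^{-\varphi(x-x')},
\end{equation}
with $\sigma$ as in \eqref{sigma}. Since $\phi*\sigma\leq C\lambda$, we have
$Z_2=1+O(\lambda)$, and the marginal of $\nu_2$ is
$\sigma_1=(1+O(\lambda))\sigma$.

We need the next statement for both measures and for general $V$. Its proof
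combines Oppenheim's trickle-down argument \cite{Opp} with the induction of
Carlen, Carvalho and Loss \cite{CCL}.

\begin{proposition}\label{prop:P}
We have $\Var_\nu z\leq C\int|\nabla z|^2\dD\nu$.
\end{proposition}

\begin{proof}
Freeze $N-n$ particles at arbitrary positions. The law of the other $n$ particles
is exchangeable. On the centered square integrable functions of one particle,
define
\[
K_ng(x)=\mathbb E[g(x_2)\,|\,x_1=x].
\]
This is a self-adjoint contraction. We claim that, uniformly in the frozen
positions,
\begin{equation}\label{Kn}
-\frac CN\leq K_n\leq\frac1{2N-n},\qquad2\leq n\leq N .
\end{equation}

Let $n=2$ and $\int g\sigma=0$. We have
\[
|\nu_2-\sigma_1\otimes\sigma_1|\leq
C\big(\lambda+\phi(x-x')\big)\sigma(x)\sigma(x').
\]
Schur's test gives $|\Cov(g(x_1),g(x_2))|\leq C\lambda\int g^2\sigma$, hence the
lower bound. For the upper bound, write $e^{-\varphi}=1-\varphi+\varphi_1$, where
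\[
0\leq\varphi_1\leq\min(\phi,\phi^2)\leq\lambda a|x|^{1-d}.
\]
The function $\varphi$ is positive definite, so
\begin{align*}
\Cov(g(x_1),g(x_2))\leq\mathbb E[g(x_1)g(x_2)]
&\leq Z_2^{-1}\iint\varphi_1(x-x')\,(g\sigma)(x)\,(g\sigma)(x')\\
&\leq C\lambda a\int g^2\sigma .
\end{align*}
Since $\lambda a=o(1/N)$ and $\Var_\sigma g\leq2\Var_{\sigma_1}g$, the claim holds
for $n=2$.

Let $n\geq3$, and suppose that $-p\leq K_{n-1}\leq p'$ for all frozen positions.
Conditioning on $x_3$ gives
\[
-p\,(1-K_n^2)\leq K_n-K_n^2\leq p'(1-K_n^2).
\]
Every $s\neq1$ in the spectrum of $K_n$ therefore satisfies
$-p\leq s\leq p'/(1-p')$. If $1$ were in the spectrum, it would be an isolated
eigenvalue. An eigenfunction would satisfy $g(x_1)=g(x_2)$ almost surely, so it
would be constant, which is excluded. This proves \eqref{Kn}.

For centered functions $g_i$, we have
\[
\Var\sum_ig_i(x_i)\leq\big(1+(n-1)\|K_n\|\big)\sum_i\Var g_i(x_i).
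\]
By duality, $\sum_i\Var\mathbb E[z|x_i]\leq(1+(n-1)\|K_n\|)\Var z$. Let $\Var_j$
be the conditional variance in the variable $x_j$. Let $A_n$ be the best constant,
over all frozen positions, in $\Var z\leq A_n\sum_j\mathbb E\Var_jz$. Then $A_1=1$,
and
\begin{align*}
n\Var z&=\sum_i\big(\mathbb E\Var(z|x_i)+\Var\mathbb E[z|x_i]\big)\\
&\leq(n-1)A_{n-1}\sum_j\mathbb E\Var_jz+\big(1+(n-1)\|K_n\|\big)\Var z .
\end{align*}
Hence $A_n\leq A_{n-1}/(1-C/N)$, so that $A_N\leq C$. We conclude with \eqref{p1}.
\end{proof}

\subsection{The regular part of the Hessian}

\begin{proposition}\label{prop:far}
Every smooth vector field $\xi=(\xi_1,\dots,\xi_N)$ with compact support satisfies
\begin{multline*}
\sum_{i<j}\Big|\int(\xi_i-\xi_j)\cdot\nabla^2\tphi(x_i-x_j)\,(\xi_i-\xi_j)\,
\dD\nu\Big|\\
\leq\frac CR\int|\nabla\xi|^2\dD\nu+C_R\int|\xi|^2\dD\nu .
\end{multline*}
\end{proposition}

\begin{proof}
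Fix $i<j$ and freeze the other particles. The pair $(x_i,x_j)$ then has the law
\eqref{pair}. Set
\[
\cD=\int\big(|\nabla_j\xi_i|^2+|\nabla_i\xi_j|^2\big)\nu_2,\qquad
\cN=\int\big(|\xi_i|^2+|\xi_j|^2\big)\nu_2 .
\]
Let $\bar\xi_i=\mathbb E[\xi_i|x_i]$ and $\bar\xi_j=\mathbb E[\xi_j|x_j]$, and
write $\xi_i-\xi_j=\bar\zeta+\zeta'$ with $\bar\zeta=\bar\xi_i-\bar\xi_j$. By
\eqref{cent},
\[
\int r_{ij}^{-2}|\zeta'|^2\nu_2\leq C\cD .
\]
By \eqref{smear}, the term which is quadratic in $\zeta'$ is at most $C\cD/R$.

Next, $\int|x|^2|\nabla^2\tphi|^2\dD x\leq C\lambda^2(Ra)^{2-d}\leq C\lambda$, and
the conditional densities are bounded. The mixed term is therefore at most
\[
C(\cD\lambda\cN)^{1/2}\leq\cD/R+C_R\lambda\cN .
\]

For the term which is quadratic in $\bar\zeta$, let
$\Gamma=e^{-\varphi}\nabla^2\tphi$. Convolution with $\Gamma$ has norm at most
$C\lambda$ on $L^2(\R^d)$ and on $L^d(\R^d)$. Indeed, this holds for
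$\nabla^2\tphi$ because Riesz transforms are bounded on these spaces \cite{St},
and
\[
\|\Gamma-\nabla^2\tphi\|_{L^1}\leq\|\phi\,\nabla^2\tphi\|_{L^1}\leq C\lambda .
\]
The product of $\bar\xi_i$ with $\bar\xi_j$ thus contributes at most
$C\lambda\|\bar\xi_i\sigma\|_{L^2}\|\bar\xi_j\sigma\|_{L^2}\leq C\lambda\cN$.

To treat the square of $\bar\xi_i$, set
$Y(x_i)=(\int|\xi_i|^2\nu_2\,\dD x_j)^{1/2}$. Then
$|\bar\xi_i|^2\sigma\leq2Y^2$ and $\|Y\|^2_{L^2}\leq\cN$. By \eqref{gs},
\[
\|\nabla Y\|_{L^2}^2\leq\int|\nabla_i\xi_i|^2\nu_2+C\cN .
\]
The inequalities of H\"older and Gagliardo--Nirenberg bound this contribution by
\[
C\|\Gamma*\sigma\|_{L^d}\|Y\|^2_{L^{2d/(d-1)}}
\leq C\lambda\|Y\|_{L^2}\|\nabla Y\|_{L^2}
\leq\frac\lambda R\int|\nabla_i\xi_i|^2\nu_2+C_R\lambda\cN .
\]
The square of $\bar\xi_j$ is treated in the same way. We integrate over the frozen
particles and sum over the pairs. Each $\nabla_j\xi_i$ with $j\neq i$ occurs once,
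and the other terms are compensated by $N\lambda=\beta$.
\end{proof}

\subsection{A many-body Hardy inequality}
Let $r_j=\min_{i\neq j}r_{ij}$, and define
\[
\omega(r)=\frac{\phi(r)^2}{(1+\phi(r))\,r^2}.
\]
For $r\leq a$, this weight is comparable to $|\nabla^2\phi|$. When $d\geq4$, we
also set
\begin{equation}\label{kb}
k=\Big\lceil\frac{d(d+2)}4\Big\rceil,\qquad b=N^{-(d+2)/d^2},\qquad
\kappa=\sum_{j\,:\,s_j\leq b}\omega(r_j),
\end{equation}
where $s_j$ is the distance from $x_j$ to its $k$-th nearest neighbor. Note that
$|s_i-s_j|\leq r_{ij}$, and that $|\nabla r_j|,|\nabla s_j|\leq\sqrt2$.

The balls $B(x_j,r_j/2)$ are disjoint, and $|x-x_i|$ is comparable to $r_{ij}$ on
the $j$-th ball when $j\neq i$. Hence, for $p>d$ and $t>0$,
\begin{equation}\label{pack}
\sum_{j\,:\,r_{ij}\geq t}r_j^d\,r_{ij}^{-p}\leq C_p\,t^{d-p}.
\end{equation}

\begin{proposition}\label{prop:H}
Let $z\in H^1$ have compact support in $\Omega$. Then
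\begin{equation}\label{H1}
\int\sum_j\omega(r_j)\,z^2\dD\mu\leq C\|\nabla z\|^2+CN\|z\|^2 .
\end{equation}
If $d\geq4$, then
\begin{equation}\label{H2}
\int\kappa\,z^2\dD\mu\leq C\|\nabla z\|^2+C\|z\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $z$ is smooth. Steps 1 and 2 are written for \eqref{H2}. They
also apply, in every dimension, with $b=\infty$ and $\psi_j=1$. In that case they
give \eqref{H1}, thanks to \eqref{force}.

\emph{Step 1: a commutator estimate.}
Let $\psi_j=\min(1,(4-s_j/b)_+)$ and $n_{ij}=(x_i-x_j)/r_{ij}$. For $i\neq j$, set
\[
\theta_{ij}=\Big(\frac{r_ir_j}{r_{ij}^2}\Big)^{d+2},\qquad
c_{ij}=\theta_{ij}\,\psi_i^2\psi_j^2\,\frac{\phi_{ij}}{1+\phi_{ij}},\qquad
S=\sum_{i\neq j}\theta_{ij}\,\psi_i^2\psi_j^2\,\omega(r_{ij}).
\]
By \eqref{pack} with $t=r_i$ and $p=2d+2$,
\begin{equation}\label{schur}
\sum_j\theta_{ij}\leq\sum_j\theta_{ij}\,\frac{r_{ij}^2}{r_j^2}\leq C .
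\end{equation}
Consider the locally Lipschitz vector field
\[
Y_j=\sum_{i\neq j}c_{ij}\,(n_{ij}\cdot\nabla_iU)\,n_{ij}.
\]
For $i\neq j$ we have $\nabla_j\nabla_iU=-\nabla^2\phi(x_i-x_j)$. Hence
\eqref{hess} gives
\[
\dv Y=-(d-1)(d-2)\,S+\sum_ie_i\cdot\nabla_iU,\qquad
e_i=\sum_{j\neq i}\dv_j(c_{ij}\,n_{ij}\otimes n_{ij}).
\]

Almost everywhere, $\nabla_jr_i$ vanishes unless $r_i=r_{ij}\geq r_j$. Moreover
$r_j\leq4b$ wherever $\psi_j\neq0$. It follows that
\[
|e_i|\leq C\sum_j\theta_{ij}\,\psi_i\psi_j\,
\frac{\phi_{ij}}{1+\phi_{ij}}\,\frac1{r_j}.
\]
The Cauchy--Schwarz inequality and \eqref{schur} give $\sum_i|e_i|^2\leq CS$.

Let $Q^2=\sum_{s_j\leq4b}|\nabla_jU|^2$. Then $|Y|\leq CQ$ by \eqref{schur}, and
$Y_j=e_j=0$ when $s_j>4b$. From the identity
\[
\int z^2\dv Y\,\dD\mu=\int\big(z^2\,Y\cdot\nabla U-2z\,Y\cdot\nabla z\big)\dD\mu,
\]
we deduce that
\[
\int Sz^2\dD\mu\leq C\int\big(\sqrt S\,Qz^2+Q^2z^2+Q|z||\nabla z|\big)\dD\mu .
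\]
By Young's inequality,
\begin{equation}\label{SQ}
\int Sz^2\dD\mu\leq C\|\nabla z\|^2+C\int Q^2z^2\dD\mu .
\end{equation}

\emph{Step 2: we have $\kappa\leq CS$.}
For each $j$, choose a nearest neighbor $j^+$. Two particles with the same nearest
neighbor are seen from it under an angle of at least $\pi/3$. Each index therefore
has at most $3^d$ preimages under $j\mapsto j^+$.

Call $l$ regular if $r_{l^+}\geq r_l/4$. Starting from $j$ with $s_j\leq b$, follow
$j,j^+,j^{++},\dots$ until a regular index $l$ is reached, say after $t$ steps.
Since $r^d\omega(r)$ is nonincreasing,
\[
\omega(r_j)\leq4^{-dt}\omega(r_l).
\]
Both $x_l$ and $x_{l^+}$ lie within $4b/3$ of $x_j$, so $\psi_l=\psi_{l^+}=1$.
Also $\theta_{ll^+}\geq4^{-d-2}$. At most $3^{dt}$ indices $j$ lead to a given $l$
in $t$ steps. Summing the geometric series gives $\kappa\leq CS$.

\emph{Step 3: counting clusters.}
For $1\leq m\leq k$, let $b_m=2^{k-m+2}b$. Let $n_m$ be the number of particles
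which have at least $m$ others within the distance $b_m$, and let $n_0=N$.

Fix $j$ and freeze the other particles. Let $E_m\subset\R^d$ be the set of
positions $x_j$ for which $j$ is counted in $n_m$. It is covered by
$n_{m-1}^{(j)}$ balls of radius $b_m$, where $n_{m-1}^{(j)}\leq n_{m-1}$ is the
count made after removing the particle $j$. We split $z$ into its conditional mean
in $x_j$ and the remainder, and we use \eqref{sob}. Since $Nb^d=N^{-2/d}$, summing
over $j$ gives
\[
\int n_mz^2\dD\mu\leq CN^{-4/d^2}\|\nabla z\|^2+CN^{-2/d}\int n_{m-1}z^2\dD\mu .
\]
By induction,
\begin{equation}\label{count}
\int n_{k-1}z^2\dD\mu\leq CN^{-4/d^2}\|\nabla z\|^2+CN^{1-2(k-1)/d}\|z\|^2 .
\end{equation}

Now $E_k=\{x_j:s_j\leq4b\}$. Applying \eqref{gs} to the function
$(1-{\rm dist}(\cdot,E_k)/b)_+$, we get
\[
\int_{E_k}|\nabla W|^2\sigma\leq Cb^{d-2}\,n_{k-1}^{(j)} .
\]
We split $z$ as before, and use \eqref{cent} and $Nb^{d-2}=N^{4/d^2}$. This gives
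\[
\int Q^2z^2\dD\mu\leq C\|\nabla z\|^2+CN^{4/d^2}\int n_{k-1}z^2\dD\mu .
\]
Since $k\geq d+2$, we have $4/d^2+1-2(k-1)/d\leq0$. Together with \eqref{count},
\eqref{SQ} and Step 2, this proves \eqref{H2}.
\end{proof}

Finally, we introduce a length scale which varies slowly. Let $t_1,\dots,t_N$ be
positive locally Lipschitz functions on $\Omega$ with $|\nabla t_j|\leq3$. Let
$\varpi(t)$ be either $\omega(t)$ or $\lambda t^{-d}e^{-t/a}$. For
$0<\delta\leq1$, set
\begin{equation}\label{ell}
\hk=\sum_j\varpi(t_j),\qquad\ell=\big(\delta^{-3}a^{-2}+\hk\big)^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:ell}
We have $|\nabla\ell|^2\leq C\delta\,\ell^2\hk\leq C\delta$, where $C$ depends only
on $d$.
\end{lemma}

\begin{proof}
Let $t_*=\min_jt_j$. Since $|\varpi'(t)|\leq C\varpi(t)(t^{-1}+a^{-1})$,
\[
|\nabla\ell|\leq C\,\ell^2\hk\,\big(\ell/t_*+\ell/a\big).
\]
We have $\ell^2\hk\leq1$ and $\ell^2/a^2\leq\delta^3$. If $t_*\geq\delta a$, then
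$\ell^2/t_*^2\leq\delta$. Otherwise $\ell^{-2}\geq c\lambda t_*^{-d}$, so that
$\ell^2/t_*^2\leq C(t_*/a)^{d-2}\leq C\delta$.
\end{proof}

\section{The corrector when $d\geq4$}\label{sec:4}

\subsection{Outline of the proof of Theorem \ref{th:2}}
We want to absorb the last term of \eqref{boch} in $\|\nabla\xi\|^2$. This requires
a Hardy inequality with a constant smaller than one. We prove a two-body
inequality with an explicit constant, valid whatever the field of the other
particles. It is sufficient as long as each particle has fewer than $k$ close
neighbors.

The remaining configurations are rare, and they surround a set of high
codimension. There we estimate $\nabla u$ directly in terms of $Lu$, by means of a
superharmonic weight, as in the proof of Rellich inequalities by Davies and Hinz
\cite{DH}.

\subsection{Particles with few neighbors}
We set $m=k-1$.

\begin{lemma}\label{lem:two}
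There is $\vartheta=\vartheta(d)<1$ such that, for $i\neq j$ and every Lipschitz
function $z$ with compact support in $\Omega$,
\[
2(d-2)\int\frac{\phi_{ij}}{r_{ij}^2}\,z^2\dD\mu\leq
\vartheta\Big(\|\nabla_jz\|^2+\frac1m\|\nabla_iz\|^2\Big)+C\|z\|^2 .
\]
\end{lemma}

\begin{proof}
Let $y$ be the product of $z$ with the square root of the density of $\mu$. In
this proof, integrals are taken with respect to Lebesgue measure. Write
$r=r_{ij}$ and $n=(x_j-x_i)/r$, and set
\[
I_1=(d-2)^2\int\phi_{ij}\,r^{-2}y^2,\qquad I_0=(d-2)^2\int r^{-2}y^2 .
\]
For $0\leq\tau\leq\frac{d-1}{d-2}$, the matrix
\[
M=I-\frac{2\tau(d-2)}{d-1}\,(I-n\otimes n)
\]
has operator norm one and satisfies $Mn=n$. Moreover, by \eqref{hess},
\[
\dv_jM=2\tau(d-2)\frac nr,\qquad
{\rm tr}(M\,\nabla_j\nabla_iU)=-2\tau(d-2)^2\frac{\phi_{ij}}{r^2}.
\]
The identity $\int\dv_j(y^2M\nabla_iU)=0$ then reads
\[
\tau I_1=\int\Big(M\nabla_jy+\tau(d-2)\frac yr\,n\Big)\cdot y\,\nabla_iU .
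\]
Since $\int2y\,n\cdot\nabla_jy/r=-(d-2)\int y^2/r^2$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{tau}
\tau I_1\leq\Big(\int|\nabla_jy|^2+\tau(\tau-1)I_0\Big)^{1/2}
\Big(\int|\nabla_iU|^2y^2\Big)^{1/2}.
\end{equation}

We use \eqref{tau} with $\tau=\tau_1$, and then with $\tau=\tau_2$ and the roles of
$i$ and $j$ exchanged. Young's inequality yields
\begin{align*}
\tau_1I_1&\leq\sqrt m\Big(\int|\nabla_jy|^2+\tau_1(\tau_1-1)I_0\Big)
+\frac1{4\sqrt m}\int|\nabla_iU|^2y^2,\\
\tau_2I_1&\leq\frac1{\sqrt m}\Big(\int|\nabla_iy|^2+\tau_2(\tau_2-1)I_0\Big)
+\frac{\sqrt m}4\int|\nabla_jU|^2y^2 .
\end{align*}
Suppose that $m\tau_1(\tau_1-1)+\tau_2(\tau_2-1)\leq0$. Adding these inequalities
and using \eqref{gs}, we obtain the claim with
\[
\vartheta=\frac{2\sqrt m}{(d-2)(\tau_1+\tau_2)}.
\]
If $d\geq5$, we take $\tau_1=\tau_2=1$. Then $\vartheta<1$, because
$m<d(d+2)/4<(d-2)^2$. If $d=4$, then $m=5$, and we take $\tau_1=4/5$ and
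$\tau_2=3/2$. The condition reads $-4/5+3/4\leq0$, and $\vartheta=\sqrt5/2.3<1$.
\end{proof}

In the rest of this section, we use \eqref{ell} with
\[
\varpi(t)=\lambda t^{-d}e^{-t/a},\qquad t_j=r_j+(s_j-3R^2a)_+,
\]
and we set $\cR=\{\min_is_i\leq2R^2a\}$.

\begin{proposition}\label{prop:few}
One can fix $R$ in such a way that every $u\in C_c^\infty(\Omega)$ satisfies
\[
\|\nabla^2u\|^2\leq C\Big(\|Lu\|^2+\|\nabla u\|^2
+\int_\cR(a^{-2}+\hk)\,|\nabla u|^2\dD\mu\Big).
\]
\end{proposition}

\begin{proof}
Let $\xi=\nabla u$. The matrix $\nabla^2(\phi-\tphi)$ vanishes for $|x|\geq Ra$.
By \eqref{hess} and \eqref{smear}, it is bounded from below by
$-((d-2)\phi+C/R)|x|^{-2}I$. Proposition \ref{prop:far}, \eqref{tag} and
\eqref{boch} give
\begin{equation}\label{split}
\Big(1-\frac CR\Big)\|\nabla\xi\|^2\leq\|Lu\|^2+C_R\|\xi\|^2+\sum_iT_i,
\end{equation}
where
\[
T_i=2(d-2)\sum_{j\neq i}\int_{r_{ij}<Ra}\frac{\phi_{ij}}{r_{ij}^2}\,
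|\xi_i|^2\dD\mu .
\]
We introduce the cut-offs
\[
\chi_{ij}=\min\Big(1,\frac{\log_+(R^2a/r_{ij})}{\log R}\Big),\qquad
\zeta_i=\min\Big(1,\Big(\frac{s_i}{R^2a}-1\Big)_+\Big),
\]
and we write $|\xi_i|^2=\zeta_i^2|\xi_i|^2+(1-\zeta_i^2)|\xi_i|^2$ in $T_i$.

Where $\zeta_i\neq0$, at most $m$ of the functions $\chi_{ij}$ are nonzero. We
apply Lemma \ref{lem:two} to the components of $\chi_{ij}\zeta_i\xi_i$ and sum over
$j$. Fix $\eps>0$ such that $(1+\eps)\vartheta<1$. The first part of $T_i$ is then
at most
\begin{multline*}
(1+\eps)\vartheta\,\|\nabla\xi_i\|^2+C\|\xi_i\|^2\\
+\frac{C}{\log^2R}\sum_{j\neq i}\int_{r_{ij}\leq R^2a}
\frac{|\xi_i|^2}{r_{ij}^2}\,\dD\mu+\frac C{a^2}\int_\cR|\xi_i|^2\dD\mu .
\end{multline*}
By \eqref{tag}, the third term is at most
$C(\log R)^{-2}\|\nabla\xi_i\|^2+C_R\|\xi_i\|^2$.

Where $\zeta_i<1$, we have $s_i\leq2R^2a$. Every $j$ with $r_{ij}<Ra$ then
satisfies $t_j=r_j\leq r_{ij}$, so that
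$\phi_{ij}r_{ij}^{-2}\leq e^R\varpi(t_j)$. The second part of $T_i$ is therefore at
most $C_R\int_\cR\hk\,|\xi_i|^2\dD\mu$. We insert these bounds in \eqref{split} and
take $R$ large.
\end{proof}

\subsection{A superharmonic weight for large clusters}
From now on $R$ is fixed. For a set $I$ of $k+1$ indices, let $\bar x_I$ be the
center of mass, and let $\rho_I^2=\sum_{j\in I}|x_j-\bar x_I|^2$. Thus $\rho_I$ is
the norm of an orthogonal projection of rank $dk$. For $dk-3<q<dk-2$, we set
\[
\Phi=\sum_{|I|=k+1}\Big(1+\frac{\rho_I^2}{a^2}\Big)^{-q/2},\qquad
F=\frac\Phi{1+\Phi}.
\]
In $\R^{dk}$, the function $g=(1+|x|^2)^{-q/2}$ satisfies
\[
-\Delta g\geq q(dk-2-q)(1+|x|^2)^{-q/2-1}\geq c_q|\nabla g|^2/g .
\]
By the Cauchy--Schwarz inequality and the concavity of $t\mapsto t/(1+t)$,
\begin{equation}\label{super}
-\Delta F\geq c_q\,|\nabla F|^2/F .
\end{equation}
Note also that $F\geq c$ on $\cR$.

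\begin{lemma}\label{lem:F}
One can fix $q=q(d)$ in such a way that $a^{-2}F+\hk\leq C(1+\kappa)$.
\end{lemma}

\begin{proof}
If $s_j\leq b$, then $\varpi(t_j)\leq\varpi(r_j)\leq C\omega(r_j)$. If $s_j>b$,
then $t_j\geq b/2$ and $\varpi(t_j)\leq1/N$, because $b/a$ grows like a positive
power of $N$. Hence $\hk\leq C(1+\kappa)$.

We turn to $F$. Since $F\leq1$, we may assume that $a^2\kappa\leq c_1$, for a small
constant $c_1$. For $\Lambda\in\{1,2,4,\dots\}$, we tile $\R^d$ by cubes $Q$ of
side $\Lambda a$. Among the particles in $Q$ with $s_j\leq2\Lambda a$, let $n_Q'$
be the number of those with $s_j\leq b$, and $n_Q''$ the number of the others.

If $\rho_I\leq\Lambda a$, the particles of $I$ lie within $2\Lambda a$ of each
other. They all satisfy $s_j\leq2\Lambda a$. Therefore
\begin{equation}\label{cells}
\Phi\leq C\sum_\Lambda\Lambda^{-q}\sum_Q\big((n_Q')^{k+1}+(n_Q'')^{k+1}\big).
\end{equation}

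A set of diameter $b$ contains at most $k$ particles with $s_j>b$, and $n''_Q=0$
unless $b<2\Lambda a$. Hence
\[
n_Q''\leq CN\min(\Lambda/\Lambda_*,1)^d,\qquad
\Lambda_*=N^{1/d}\,b/a=N^{-2/d^2}/a .
\]
Since $\sum_Qn_Q''\leq N$ and $0<q<dk$, these terms contribute to \eqref{cells} at
most
\[
C_qN^{k+1}\Lambda_*^{-q}\leq C_q\,a^2N^{e(q)},\qquad
e(q)=k+1-\frac{q-2}{d-2}+\frac{2q}{d^2}.
\]
By the choice of $k$ in \eqref{kb},
\[
e(dk-2)=\frac{d(d+2)-4k}{d(d-2)}-\frac4{d^2}<0 .
\]
We fix $q$ so close to $dk-2$ that $e(q)\leq0$.

Consider now the particles counted in $n_Q'$. Their balls $B(x_j,r_j/2)$ are
disjoint and $r_j\leq2\Lambda a$. At least half of them thus satisfy
$r_j\leq C\Lambda a\,(n_Q')^{-1/d}$. Since
$a^2\omega(r)\geq\frac12\min(1,(a/r)^{2d-2})$, they contribute to $a^2\kappa$ at
least
\[
c\min\big(1,\Lambda^{2-2d}(n_Q')^{3-2/d}\big).
\]
If $c_1$ is small, the minimum is always attained by the second term. Hence
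$\sum_Q(n_Q')^{3-2/d}\leq C\Lambda^{2d-2}a^2\kappa$. With
$p=(k+1)/(3-2/d)\geq1$, we get
\[
\sum_Q(n_Q')^{k+1}\leq\big(C\Lambda^{2d-2}a^2\kappa\big)^p
\leq C\Lambda^{(2d-2)p}\,a^2\kappa .
\]
Finally, $(2d-2)p<\frac{2d}3(k+1)\leq dk-3<q$. The sum over $\Lambda$ in
\eqref{cells} converges, and $F\leq\Phi\leq Ca^2(1+\kappa)$.
\end{proof}

\begin{lemma}\label{lem:Q}
For every Lipschitz function $u$ with compact support in $\Omega$,
\[
\cQ(u):=\int\Big(F|\nabla u|^2+\frac{|\nabla F|^2}F\,u^2\Big)\dD\mu
\leq C\int\big(\nabla u\cdot\nabla(Fu)+Fu^2\big)\dD\mu .
\]
\end{lemma}

\begin{proof}
Let $\Phi_j$ be the part of $\Phi$ coming from the sets $I$ which contain $j$.
Write $F=F^{(j)}+F_j$, where $F^{(j)}$ is defined with $\Phi-\Phi_j$ in place of
$\Phi$. Then $F^{(j)}$ does not depend on $x_j$, and
$0\leq F_j\leq\Phi_j/(1+\Phi)$. In particular $\sum_jF_j\leq(k+1)F$.

Let $y$ be the product of $u$ with the square root of the density of $\mu$.
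Integrating by parts, we find
\begin{align*}
\int\nabla_ju\cdot\nabla_j(F_ju)\,\dD\mu
&=\int F_j\Big(|\nabla_jy|^2+\frac14|\nabla_jU|^2y^2\Big)\dD x\\
&\qquad-\frac12\int\big(\Delta_jF+F_j\Delta_jU\big)y^2\,\dD x\\
&\geq\frac12\int\big(F_j|\nabla_ju|^2-u^2\Delta_jF-CF_ju^2\big)\dD\mu .
\end{align*}
We add the identity
$\int\nabla_ju\cdot\nabla_j(F^{(j)}u)\,\dD\mu=\int F^{(j)}|\nabla_ju|^2\dD\mu$, sum
over $j$, and use \eqref{super}.
\end{proof}

\begin{proposition}\label{prop:many}
Every $u\in C_c^\infty(\Omega)$ satisfies
\[
\int_\cR(a^{-2}+\hk)\,|\nabla u|^2\dD\mu\leq C\big(\|Lu\|^2+\|u\|^2\big).
\]
\end{proposition}

\begin{proof}
Set $u_1=u/\ell$, $z=\sqrt F\,u_1$, $A=-\nabla\ell/\ell$ and $G=F\ell^{-2}u$. Then
$\|\nabla z\|^2\leq2\cQ(u_1)$ and $\|z\|^2=\langle u,G\rangle$. By Lemmas
\ref{lem:ell} and \ref{lem:F}, we have $|A|^2\leq C\delta(1+\kappa)$. Hence
\eqref{H2} gives
\begin{equation}\label{Az}
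\int|A|^2z^2\dD\mu\leq C\delta\big(\cQ(u_1)+\|z\|^2\big).
\end{equation}
A direct computation shows that
\[
\langle Lu,G\rangle=\int\big(\nabla u_1\cdot\nabla(Fu_1)
-u_1^2\,A\cdot\nabla F-|A|^2z^2\big)\dD\mu .
\]
By \eqref{Az}, the last two terms are bounded by
$C\sqrt\delta\,(\cQ(u_1)+\|z\|^2)$. We fix $\delta$ small and apply Lemma
\ref{lem:Q}, which yields
\[
\cQ(u_1)+\|z\|^2\leq C\big(\|Lu\|+\|u\|\big)\|G\| .
\]
On the other hand, Lemma \ref{lem:F} gives $F\ell^{-2}\leq C(1+\kappa)$. By
\eqref{H2} again,
\[
\|G\|^2=\int F\ell^{-2}z^2\dD\mu\leq C\big(\cQ(u_1)+\|z\|^2\big).
\]
Therefore $\cQ(u_1)+\|z\|^2\leq C(\|Lu\|^2+\|u\|^2)$. Finally, by \eqref{Az},
\[
\int F\ell^{-2}|\nabla u|^2\dD\mu=\int F|\nabla u_1-Au_1|^2\dD\mu
\leq C\big(\cQ(u_1)+\|z\|^2\big).
\]
Since $F\geq c$ on $\cR$, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:2} for $d\geq4$}
Propositions \ref{prop:few} and \ref{prop:many} give
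\[
\|\nabla^2u\|\leq C\big(\|Lu\|+\|u\|\big)
\]
on $C_c^\infty(\Omega)$. By Lemma \ref{lem:esa}, this holds on the whole domain of
$L$. By Proposition \ref{prop:P}, the operator $L$ has a bounded inverse on
$L^2_0(\mu)$. Hence $\cB=\nabla L^{-1}$ satisfies \eqref{B1}. The operator
$\nabla L^{-1}\nabla^*$ is an orthogonal projection, which gives \eqref{B2}.
Finally, \eqref{B3} holds with equality. \qed

\section{The corrector when $d=3$}\label{sec:5}

\subsection{Outline of the proof of Theorem \ref{th:2}}
The constant given by the proof of Lemma \ref{lem:two} is too large in dimension
three. However, now $a=\lambda=\beta/N$, and the set
\[
\cR=\Big\{\min_jr_j<Ra\Big\}
\]
has small probability. A first corrector is built from the regularized measure
$\tmu$. It satisfies \eqref{B3} up to an error supported in $\cR$. A second
corrector acts at the length scale $\ell$ and controls this error.

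\subsection{The macroscopic corrector}

\begin{proposition}\label{prop:macro}
One can fix $R$ in such a way that there is a linear map $\cB_1$ which satisfies
\eqref{B1}, \eqref{B2} and, for $f$ as in \eqref{B3},
\[
\langle\nabla f,\cB_1f\rangle\geq\frac12\|f\|^2-C_1\|\one_\cR f\|^2 .
\]
\end{proposition}

\begin{proof}
We use Bochner's identity for $\tmu$ and Proposition \ref{prop:far}, with $R$ fixed
large enough. Together with Lemma \ref{lem:esa} and Proposition \ref{prop:P}, this
gives
\begin{equation}\label{H2t}
\|\nabla u\|_{L^2(\tmu)}+\|\nabla^2u\|_{L^2(\tmu)}\leq C\|\tL u\|_{L^2(\tmu)}
\end{equation}
on the domain of $\tL$.

Let $D=U-\tU\geq0$. It vanishes outside $\cR$. The conditional densities are
bounded, so
\[
\int D\,\dD\tmu\leq CN^2\int_{|x|<Ra}\phi\,\dD x\leq CN^2a^3\leq C .
\]
By Jensen's inequality, the function
\[
w=\frac{\dD\mu}{\dD\tmu}=\frac{e^{-D}}{\int e^{-D}\dD\tmu}
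\]
satisfies $w\leq C$ everywhere. Moreover $w\geq1$ outside $\cR$.

If $f\in L^2_0(\mu)$, then $wf\in L^2_0(\tmu)$, and we set
\[
\cB_1f=\nabla\tL^{-1}(wf).
\]
The bound \eqref{B1} follows from \eqref{H2t} and $w\leq C$. The function
$w\nabla^*J$ is the image of $wJ$ by the adjoint of $\nabla$ in $L^2(\tmu)$. Hence
$\cB_1\nabla^*J$ is an orthogonal projection of $wJ$ in $L^2(\tmu)$, which gives
\eqref{B2}.

We claim that every smooth compactly supported vector field $\xi$ satisfies
\begin{equation}\label{err}
\|\nabla D\cdot\xi\|^2\leq C\int\big(|\xi|^2+|\nabla\xi|^2\big)\dD\tmu .
\end{equation}
Let $\chi_i=\min(1,(2-r_i/(Ra))_+)$. Since $\nabla_iD=0$ unless $r_i<Ra$,
\[
|\nabla D\cdot\xi|^2\leq|\nabla D|^2\sum_i\chi_i^2|\xi_i|^2 .
\]
We use $|\nabla D|\leq|\nabla U|+|\nabla\tU|$, the inequality \eqref{force} for both
measures, and $w\leq C$. This gives
\[
\int|\nabla D|^2\chi_i^2|\xi_i|^2\dD\mu\leq C\int|\nabla\xi_i|^2\dD\tmu
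+C(a^{-2}+N)\int_{r_i\leq2Ra}|\xi_i|^2\dD\tmu .
\]
Since $N\leq a^{-2}$ and $Na=\beta$, the claim follows from \eqref{tag}.

The density of $\mu$ vanishes to infinite order at the collisions. For $f$ as in
\eqref{B3} and $u\in C_c^\infty(\R^{3N})$, we can therefore integrate by parts:
\[
\langle\nabla f,\nabla u\rangle=\langle f,\tL u+\nabla D\cdot\nabla u\rangle .
\]
By Lemma \ref{lem:esa}, \eqref{H2t} and \eqref{err}, this identity extends to
$u=\tL^{-1}(wf)$. Since $\nabla D$ vanishes outside $\cR$, we obtain
\[
\langle\nabla f,\cB_1f\rangle\geq\int wf^2\dD\mu-C\|\one_\cR f\|\,\|f\|
\geq\|f\|^2-\|\one_\cR f\|^2-C\|\one_\cR f\|\,\|f\| .
\]
We conclude with Young's inequality.
\end{proof}

\subsection{The microscopic corrector}
We now use \eqref{ell} with $\varpi=\omega$ and $t_j=r_j$. Here
$\omega(r)=a^2r^{-3}(r+a)^{-1}$.

\begin{lemma}\label{lem:hess}
For all $\xi\in\R^{3N}$, we have $|\xi\cdot\nabla^2U\,\xi|\leq C\ell^{-2}|\xi|^2$.
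\end{lemma}

\begin{proof}
By \eqref{hyp} and \eqref{hess}, it suffices to prove that
$\sum_{j\neq i}a\,r_{ij}^{-3}\leq C(a^{-2}+\hk)$ for every $i$. If $r_j\leq a$,
then $a\,r_{ij}^{-3}\leq2\omega(r_j)$. If $r_j>a$, then $r_{ij}>a$, and
\[
a\,r_{ij}^{-3}=\big(a^2r_j^{-4}\big)^{3/7}
\big(a^{1/4}r_j^3\,r_{ij}^{-21/4}\big)^{4/7}
\leq2\omega(r_j)+a^{1/4}r_j^3\,r_{ij}^{-21/4}.
\]
By \eqref{pack} with $t=a$, the last terms add up to at most $Ca^{-2}$.
\end{proof}

\begin{proposition}\label{prop:micro}
There is a linear map $\cB_2$ which satisfies \eqref{B1}, \eqref{B2} and, for $f$
as in \eqref{B3},
\[
\|\one_\cR f\|^2\leq C_2\,\langle\nabla f,\cB_2f\rangle+\frac{C_2}N\|f\|^2 .
\]
\end{proposition}

\begin{proof}
We take $\delta$ so small that $|\nabla\ell|\leq1/2$. Note that $\ell\leq a$, and
that $\ell$ tends to zero at the collisions. With $\chi$ as in the proof of Lemma
\ref{lem:core}, the functions $\chi_n=\chi((|\log\ell|+|x|)/n)$ have compact
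support in $\Omega$. They converge to $1$ and satisfy
$\ell|\nabla\chi_n|\leq C/n$.

Let $\mathcal H$ be the Hilbert space of those $u\in H^1_{\rm loc}(\Omega)$ for
which $u$ and $\ell\nabla u$ belong to $L^2(\mu)$. Given $f$, let
$u\in\mathcal H$ be the solution of
\begin{equation}\label{res}
\langle u,z\rangle+\langle\ell\nabla u,\ell\nabla z\rangle=\langle f,z\rangle
\qquad\text{for all }z\in\mathcal H .
\end{equation}
We set $\cB_2f=\ell^2\nabla u$. Taking $z=u$ gives
\begin{equation}\label{en}
\langle f,f-u\rangle=\|f-u\|^2+\|\ell\nabla u\|^2\leq\|f\|^2,\qquad
\|u\|\leq\|f\| .
\end{equation}

\emph{Proof of \eqref{B1}.}
Since $\ell$ is locally Lipschitz, $u\in H^2_{\rm loc}(\Omega)$. We apply
\eqref{boch} to $\xi=\chi_n\ell^2\nabla u$. We have
\begin{gather*}
\nabla^*\xi=\chi_n(f-u)-\ell^2\nabla\chi_n\cdot\nabla u,\\
|\nabla\xi-\nabla\xi^\top|\leq2|\nabla(\chi_n\ell^2)|\,|\nabla u|
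\leq C\ell|\nabla u| .
\end{gather*}
By Lemma \ref{lem:hess}, $|\xi\cdot\nabla^2U\,\xi|\leq C\ell^2|\nabla u|^2$.
Letting $n\to\infty$ and using \eqref{en}, we get \eqref{B1}.

\emph{Proof of \eqref{B2}.}
Let $f=\nabla^*J$, and take $z=\ell^2u$ in \eqref{res}. Since
$|\nabla\ell|\leq1/2$,
\[
\frac12\big(\|\ell u\|^2+\|\ell^2\nabla u\|^2\big)
\leq\|J\|\,\big(\|\ell u\|+\|\ell^2\nabla u\|\big).
\]
This gives \eqref{B2}.

\emph{The estimate on $\cR$.}
We apply \eqref{H1} to $\chi_n\ell u$ and let $n\to\infty$. By Lemma
\ref{lem:ell},
\[
\int\hk\,\ell^2u^2\dD\mu\leq C\|\ell\nabla u\|^2
+C\delta\int\hk\,\ell^2u^2\dD\mu+CNa^2\|u\|^2 .
\]
The left-hand side is finite, since $\hk\,\ell^2\leq1$. We fix $\delta$ so small
that the second term on the right can be absorbed. On $\cR$ we have
$\hk\geq\omega(Ra)\geq ca^{-2}$, hence $\hk\,\ell^2\geq c$. Since
$Na^2=\beta^2/N$, it follows from \eqref{en} that
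\[
\|\one_\cR f\|^2\leq2\|f-u\|^2+2\|\one_\cR u\|^2
\leq C\langle f,f-u\rangle+\frac CN\|f\|^2 .
\]
If $f$ is as in \eqref{B3}, then $f\in\mathcal H$. Taking $z=f$ in \eqref{res}
gives $\langle f,f-u\rangle=\langle\nabla f,\cB_2f\rangle$.
\end{proof}

\subsection{Proof of Theorem \ref{th:2} for $d=3$}
We set $\cB=4(\cB_1+C_1C_2\,\cB_2)$. This map satisfies \eqref{B1} and \eqref{B2}.
By Propositions \ref{prop:macro} and \ref{prop:micro},
\[
\langle\nabla f,\cB f\rangle\geq4\Big(\frac12-\frac{C_1C_2}N\Big)\|f\|^2 .
\]
This gives \eqref{B3} for $N\geq4C_1C_2$. \qed

\section{Conclusion}\label{sec:6}

We have shown that the inertial Coulomb gas in dimension $d\geq3$ has an $L^2$
relaxation time which stays bounded as $N\to\infty$, at every temperature of the
mean-field regime. The Hessian of the potential is not controlled pointwise. It is
controlled in the sense of quadratic forms, by using the derivatives with respect
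to the neighboring particles and the superharmonicity of the Coulomb kernel.

Several questions are not addressed here. The constants $c$ and $N_0$ depend on
$\beta$, so Theorem \ref{th:1} says nothing about regimes in which
$\beta\to\infty$ with $N$. We do not obtain the decay of the relative entropy, nor
the $H^2$ estimate for $d=3$. Finally, the proof does not cover the logarithmic
kernel in the plane, or Riesz kernels which are more singular than the Coulomb one.

\begin{thebibliography}{99}

\bibitem{BGH} F. Baudoin, M. Gordina and D. P. Herzog, \emph{Gamma calculus beyond
Villani and explicit convergence estimates for Langevin dynamics with singular
potentials}, Arch. Ration. Mech. Anal. 241 (2021).

\bibitem{BM} S. Becker and A. Menegaki, \emph{Spectral gaps for mean-field Coulomb
gases}, arXiv:2608.21215.

\bibitem{CHSG} E. Camrud, D. P. Herzog, G. Stoltz and M. Gordina, \emph{Weighted
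$L^2$-contractivity of Langevin dynamics with singular potentials}, Nonlinearity 35
(2022).

\bibitem{CLW} Y. Cao, J. Lu and L. Wang, \emph{On explicit $L^2$-convergence rate
estimate for underdamped Langevin dynamics}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{CCL} E. A. Carlen, M. C. Carvalho and M. Loss, \emph{Determination of the
spectral gap for Kac's master equation and related stochastic evolution}, Acta
Math. 191 (2003).

\bibitem{CLRW} F. Chen, Y. Lin, Z. Ren and S. Wang, \emph{Uniform-in-time
propagation of chaos for kinetic mean field Langevin dynamics}, arXiv:2307.02168.

\bibitem{CGP} Z.-Q. Chen, M. Grothaus and O. Pfohl, \emph{Hypocoercivity for
Hamiltonian diffusions with singular drift}, arXiv:2607.02777.

\bibitem{CG} F. Conrad and M. Grothaus, \emph{Construction, ergodicity and rate of
convergence of $N$-particle Langevin dynamics with singular potentials}, J. Evol.
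Equ. 10 (2010).

\bibitem{DH} E. B. Davies and A. M. Hinz, \emph{Explicit constants for Rellich
inequalities in $L_p(\Omega)$}, Math. Z. 227 (1998).

\bibitem{DMS} J. Dolbeault, C. Mouhot and C. Schmeiser, \emph{Hypocoercivity for
linear kinetic equations conserving mass}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{FK} F. Filbet and M. Kang, \emph{Trend to equilibrium and diffusion limit
for the inertial Kuramoto-Sakaguchi equation}, arXiv preprint (2023).

\bibitem{GLNW} A. Guillin, W. Liu, B. Nectoux and L. Wu, \emph{From one particle to
$N$ particles: uniform transport-information and log-Sobolev inequalities for
Coulomb gases on the torus}, arXiv:2610.35350.

\bibitem{GLWZ} A. Guillin, W. Liu, L. Wu and C. Zhang, \emph{The kinetic
Fokker--Planck equation with mean field interaction}, J. Math. Pures Appl. 150
(2021).

\bibitem{GM} A. Guillin and P. Monmarch\'e, \emph{Uniform long-time and propagation
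of chaos estimates for mean field kinetic particles in non-convex landscapes},
J. Stat. Phys. 185 (2021).

\bibitem{HN} B. Helffer and F. Nier, \emph{Hypoelliptic estimates and spectral
theory for Fokker--Planck operators and Witten Laplacians}, Lecture Notes in Math.
1862, Springer, 2005.

\bibitem{Her} F. H\'erau, \emph{Hypocoercivity and exponential time decay for the
linear inhomogeneous relaxation Boltzmann equation}, Asymptot. Anal. 46 (2006).

\bibitem{HM} D. P. Herzog and J. C. Mattingly, \emph{Ergodicity and Lyapunov
functions for Langevin dynamics with singular potentials}, Comm. Pure Appl. Math.
72 (2019).

\bibitem{LM} Y. Lu and J. C. Mattingly, \emph{Geometric ergodicity of Langevin
dynamics with Coulomb interactions}, Nonlinearity 33 (2020).

\bibitem{Opp} I. Oppenheim, \emph{Local spectral expansion approach to high
dimensional expanders, Part I: descent of spectral gaps}, Discrete Comput. Geom. 59
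(2018).

\bibitem{Ros} M. Rosenzweig, \emph{Uniform logarithmic Sobolev inequalities for the
2D Coulomb gas at the diffusive temperature scale}, arXiv:2608.24863.

\bibitem{St} E. M. Stein, \emph{Singular integrals and differentiability properties
of functions}, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
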